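\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\Z{\mathbf Z}\def\R{\mathbf R}\def\Q{\mathbf Q}\def\C{\mathbf C}\def\T{\mathbf T}
\def\om{\omega}\def\x{\times}\def\Sig{\Sigma}\def\ve{\varepsilon}

\begin{document}

\title{Lagrangian tori and the moduli of symplectic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a finitely generated subgroup $M$ of $GL(n,\Z)$, we construct a closed simply connected $4$--manifold and a linear family $\om_v$ of symplectic forms on it, obtained by adding flux along Lagrangian tori. For nonzero integer vectors, $\om_v$ and $\om_{v'}$ are symplectomorphic exactly when $v$ and $v'$ lie in the same orbit of $M$. The topology of the manifold and its Seiberg--Witten invariants detect only the orbit of $GL(n,\Z)$. It follows that the symplectomorphisms of a simply connected $4$--manifold can act on homology through a group which is not finitely generated, and that the symplectomorphism problem can be unsolvable within one deformation class on one such manifold.
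\end{abstract}

\maketitle

\section{Introduction}

Fix a closed simply connected smooth $4$--manifold and a deformation class of symplectic forms on it. When are two of these forms symplectomorphic? Their cohomology classes must be related by an isometry of the intersection form which respects the Chern class and the Seiberg--Witten invariant. In the cases which are understood, namely rational surfaces \cite{LL} and K\"ahler forms on the K3--surface \cite{AV}, the answer is of this arithmetic kind. The same is true of the companion problems in topology. Homeomorphisms realize every isometry \cite{Fr}, and in high dimensions the diffeomorphisms of a simply connected manifold act on cohomology through an arithmetic group \cite{Su}.

The inequivalent forms of \cite{McT,Sm} are separated by their Chern classes and are not deformation equivalent; see the survey \cite{Sa}. The recently discovered nonisotopic cohomologous forms \cite{LWXZ,T4} live on manifolds which are not simply connected, and those of \cite{LWXZ} are symplectomorphic by construction. The infinite generation theorems of \cite{SS,Smi} concern symplectomorphisms which act trivially on homology. The Horikawa surfaces, long the test case for finer invariants, have turned out to be symplectomorphic \cite{AAK}.

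Our starting point is the work of Fintushel and Stern \cite{FS}. Following Vidussi \cite{V}, they studied Lagrangian tori which are products of two circles, and distinguished them by the Seiberg--Witten invariants of surgeries. They also asked about symplectically inequivalent tori which their calculations did not separate. We show that for symplectic forms there is a real gap between symplectic equivalence and Seiberg--Witten theory, and that every finitely generated group of integer matrices appears in it.

The examples come from flat surface bundles over surfaces. A product torus in such a bundle is Lagrangian, and any multiple of its Thom form can be added to the symplectic form. Sliding a handle of the base changes this flux by the holonomy, which we arrange to be the given group $M$. We then kill the fundamental group by logarithmic transforms. Their multiple fibers form a link $L$ of very small pseudoholomorphic tori, and every symplectomorphism preserves $L$ up to isotopy. Thus the fundamental group of the complement of $L$ is a symplectic invariant, and it remembers the holonomy.

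We write vectors $v\in\R^n$ as rows. The main result is the following.

\begin{thm}\label{main}
Let $M$ be a finitely generated subgroup of $GL(n,\Z)$. There is a closed simply connected symplectic $4$--manifold $(X,\om)$ with $b^+>1$, containing Lagrangian tori $T_1,\dots,T_n$ and $T_1^*,\dots,T_n^*$ with $T_i^*\cdot T_j=\delta_{ij}$, and there are closed forms $\xi_i$ Poincar\'e dual to the $T_i^*$, such that
\[ \om_v=\om+v_1\xi_1+\dots+v_n\xi_n \]
is symplectic for all $v\in\R^n$ and the following hold. For a diffeomorphism $f$ of $X$, let $\Theta(f)$ be the matrix $(T_i^*\cdot f_*T_j)$.

{\rm(a)} Let $v,v'\in\Z^n$ be nonzero. The matrices $\Theta(f)$ of the diffeomorphisms $f$ with $f^*\om_{v'}=\om_v$ are exactly the elements $m\in M$ with $v'm=v$, and $\Theta$ takes compositions of such maps to products. In particular $\om_v$ and $\om_{v'}$ are symplectomorphic if and only if $v\in v'M$.

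{\rm(b)} For every $g\in GL(n,\Z)$ there is an orientation-preserving homeomorphism of $X$ which preserves the Chern class and the Seiberg--Witten invariant and pulls $[\om_v]$ back to $[\om_{vg}]$ for all $v$.
\end{thm}

\begin{cor}\label{cor}
Each of the following occurs on some closed simply connected smooth $4$--manifold $X$.

{\rm(a)} One deformation class contains infinitely many pairwise nonsymplectomorphic forms whose cohomology classes are all related by homeomorphisms preserving the Chern class and the Seiberg--Witten invariant.

{\rm(b)} For some symplectic form, the image of the symplectomorphism group in $\operatorname{Aut}H_2(X;\Z)$ is not finitely generated. In particular it is not arithmetic.

{\rm(c)} There is a linear family $\om_v$, $v\in\R^{16}$, of symplectic forms for which no algorithm decides, given $v,v'\in\Z^{16}$, whether $\om_v$ and $\om_{v'}$ are symplectomorphic.
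\end{cor}

Unsolvability phenomena are known for exact symplectic manifolds of high dimension \cite{Se,ML}. In (c) the manifold is closed, and both the smooth structure and the deformation class are fixed.

The central question of the subject is whether cohomologous forms on a closed $4$--manifold must be symplectomorphic \cite{Sa}. We do not settle it, because we do not know whether the homeomorphisms in Theorem~\ref{main}(b) can be replaced by diffeomorphisms. We do show that a positive answer would have strong consequences for smooth topology.

\begin{cor}\label{dich}
There is a closed simply connected symplectic $4$--manifold $X$ with $b^+>1$ for which at least one of the following holds.

{\rm(i)} $X$ carries infinitely many pairwise nonsymplectomorphic forms with the same cohomology class and the same Chern class.

{\rm(ii)} In the group of isometries of $H_2(X;\Z)$ which preserve the Seiberg--Witten invariant, those induced by diffeomorphisms have infinite index.
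\end{cor}

Alternative (ii) is the opposite of what Friedman and Morgan conjectured for minimal algebraic surfaces \cite{FM}.

\section{Pseudoholomorphic curves and embedded tori}\label{curves}

Let $(Y,\om_0)$ be a closed symplectic $4$--manifold containing disjoint Lagrangian tori $R_1,\dots,R_r$, each with a chosen primitive loop $x_j$. Suppose that
\begin{equation}\label{hyp}
\text{there are disjoint connected open sets $O_j\supset R_j$ with $H_1(O_j\setminus R_j;\Z)=0$.}
\end{equation}
Put $\T=\C/(\Z+i\Z)$. By the Lagrangian neighborhood theorem, a neighborhood of $R_j$ in $O_j$ can be identified with $D\x\T$, where $D\subset\C$ is a small disk, so that $\om_0=\operatorname{Re}(du\wedge dw)$ and $x_j$ is the real direction of $\T$. Let $N_j$ be the quotient of $\{\zeta\mid\zeta^2\in D\}\x\T$ by the free involution $(\zeta,w')\mapsto(-\zeta,w'+\frac12)$, and let $L_j\subset N_j$ be the torus $\zeta=0$. The formulas
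\[ u=\zeta^2,\qquad w=w'-\frac1{2\pi i}\log\zeta \]
identify $N_j\setminus L_j$ holomorphically with $(D\setminus0)\x\T$. Let $X$ be the result of replacing each $D\x\T$ by $N_j$. These are logarithmic transforms of multiplicity two. We continue to write $O_j$ for the corresponding open sets of $X$.

Put $L=\bigcup L_j$. Then $X\setminus L=Y\setminus\bigcup R_j$, and if $\mu_j$ is a meridian of $R_j$, then
\begin{equation}\label{mer}
\text{the meridian of $L_j$ is $\mu_j^2x_j^{-1}$.}
\end{equation}
Since $du\wedge dw=2\zeta\,d\zeta\wedge dw'$, the form $\om_0$ extends to a closed form on $X$ which vanishes along $L$. The next argument borrows the idea of Lee and Parker \cite{LP} that a holomorphic $2$--form can be used to trap curves near its zero set.

\begin{prop}\label{small}
There are a symplectic form $\om'$ on $X$, equal to $\om_0$ outside a compact subset of $\bigcup O_j$, and an $\om'$--tame almost complex structure $J$ with these properties.

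{\rm(a)} The $L_j$ are regular $J$--holomorphic tori, and their classes are primitive and distinct.

{\rm(b)} If $\ve_j$ is the area of $L_j$, then $L_j$ is the only $J$--holomorphic stable map of genus one and area $\ve_j$.
\end{prop}

\begin{proof}
By \eqref{hyp} the meridian of $L_j$ bounds in $O_j\setminus L_j$. So some $2$--cycle in $O_j$ has intersection number $1$ with $L_j$, and the classes $[L_j]$ are primitive and distinct. Let $\eta_j$ be a closed form dual to this cycle, with compact support in $O_j$.

Write $N_j(t)=\{|\zeta|\le t\varrho\}$, where $\varrho$ is so small that $N_j(5)\subset N_j$. As $H^2(N_j;\R)$ is detected by $L_j$, we may change $\eta_j$ by an exact form so that on $N_j(4)$ it is the K\"ahler form of a flat metric. Let $I$ be the complex structure of $N_j$. On $N_j(4)\setminus L_j$ we have $\om_0=\kappa\,\langle I'\cdot,\cdot\rangle$, where $\kappa$ is a positive function and $I'$ is an orthogonal almost complex structure which anticommutes with $I$.

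Choose a function $s(|\zeta|)$ with values in $[0,\pi/2]$ which vanishes exactly on $N_j(1)$ and equals $\pi/2$ outside $N_j(3)$. On $N_j(4)$ set $J=(\cos s)I+(\sin s)I'$. Then for every tangent vector $e$,
\begin{equation}\label{pos}
\om_0(e,Je)=\kappa\sin s\,|e|^2,\qquad \eta_j(e,Je)=\cos s\,|e|^2 .
\end{equation}
Extend $J$ over the rest of $X$ so that it is compatible with $\om_0$ there, and fix a Hermitian metric. Put
\[ \om'=\om_0+\sum\ve_j\eta_j, \]
where the $\ve_j>0$ are small and distinct and $\max\ve_j<2\min\ve_j$. By \eqref{pos} and compactness, $\om'$ tames $J$, and so it is symplectic. The normal operator of $L_j$ is the $\bar\partial$--operator of a nontrivial flat line bundle on an elliptic curve. This is an isomorphism, which proves (a).

Outside $\bigcup N_j(2)$ we have $\om'(e,Je)\ge c|e|^2$, with $c>0$ independent of the small numbers $\ve_j$. By the monotonicity lemma there is a constant $\hbar>0$, also independent of them, such that every closed nonconstant $J$--curve which leaves $\bigcup N_j(3)$ has area at least $\hbar$. Take all $\ve_j<\hbar$.

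A connected nonconstant curve of area less than $\hbar$ lies in some $N_i(3)$, where $\om_0$ is exact. By \eqref{pos} it lies in $N_i(1)$. There $J=I$, so the holomorphic function $\zeta^2$ is constant on the curve. Thus the curve covers either $L_i$ or a regular fiber, and a regular fiber has area $2\ve_i$. Our conditions on the $\ve_i$ now show that a stable map of area $\ve_j$ has one nonconstant component, which maps isomorphically to $L_j$. If the genus is one, stability allows no other components.
\end{proof}

Taubes counts such tori to obtain numerical invariants \cite{Ta}. We need more than a number: the cobordism which proves invariance of the count consists of embedded tori, so it gives an isotopy. Curve counts which retain isotopy or homotopy data also occur, in other settings, in \cite{ES,SW}.

\begin{thm}\label{link}
Let $f$ be a diffeomorphism of $X$ such that $f^*\om'$ is cohomologous to $\om'$ and is joined to $\om'$ by a path of symplectic forms. Then $f$ is isotopic to a diffeomorphism which takes each oriented torus $L_j$ to itself.
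\end{thm}

\begin{proof}
Put $A_j=[L_j]$. Then $c_1(A_j)=0$ and $A_i\cdot A_j=0$ for all $i,j$. Choose a path $J_t$ from $J$ to $f^*J$ which is tamed by the given path of forms and is generic for $0<t<1$. Let $\mathcal M$ be the space of tuples $(t,C_1,\dots,C_r)$, where $C_j$ is a $J_t$--holomorphic stable map of genus one in the class $A_j$. We use the standard transversality, compactness and intersection theorems; see \cite{W}.

Over $t=0$ the space $\mathcal M$ consists of the single regular point $L$. Over $t=1$, the curve $f(C_j)$ is $J$--holomorphic, and it has area $\ve_j$ because $f^*[\om']=[\om']$. So over $t=1$ the space $\mathcal M$ is either empty or the single regular point $f^{-1}(L)$.

Let $0<t<1$. A simple $J_t$--curve of genus $g$ has index $2(g-1+c_1)$. This is at least $-1$ by genericity, and hence at least $0$. Thus simple spheres have $c_1\ge1$ and simple tori have $c_1\ge0$. Every nonconstant component of $C_j$ covers a curve of one of these two kinds. Since $c_1(A_j)=0$, none of them covers a sphere. It follows that $C_j$ is a smooth torus covering a simple torus, and the covering is trivial because $A_j$ is primitive. By the adjunction formula $C_j$ is embedded. The $C_j$ have different classes, and by positivity of intersections they are disjoint.

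Hence $\mathcal M$ is a compact $1$--manifold whose points are embedded oriented links, and its boundary lies over $t=0,1$. The arc of $\mathcal M$ which starts at $L$ must end at $f^{-1}(L)$. Now apply the isotopy extension theorem.
\end{proof}

\section{The flux invariant}\label{flux}

Theorem~\ref{link} allows us to use the fundamental group of $X\setminus L$. In this section we explain how a $2$--form interacts with this group, and we prove the algebraic facts which will be needed.

\begin{defn}
Let $V$ be a connected manifold, and let $d\in H^2(V;\R)$ vanish on $\pi_2(V)$. For commuting elements $x,y\in\pi_1(V)$, the \emph{flux} $d(x,y)$ is the value of $d$ on any map of a torus which takes the standard generators to $x$ and $y$.
\end{defn}

Two such maps differ in homology by a spherical class, so the flux is well defined. It is unchanged when $x$ and $y$ are conjugated by the same element. If a diffeomorphism $f$ of $V$ induces the automorphism $\theta$, then $(f^*d)(x,y)=d(\theta x,\theta y)$.

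Recall that a subgroup is \emph{malnormal} if it meets its conjugate by any element outside it trivially. Throughout the paper,
\[ H=A_5*A_5,\qquad h=st, \]
where $s$ has order $2$ in the first factor and $t$ has order $3$ in the second. The group $H$ is perfect. It is normally generated by $h$, because setting $s=t^{-1}$ kills $s$ and $t$, and $A_5$ is simple. The element $h$ is cyclically reduced of length two, is not a proper power, and is not conjugate to its inverse. So $\langle h\rangle$ is an infinite cyclic malnormal subgroup of $H$.

\begin{lem}\label{mal}
Let $g_1,\dots,g_r$ be elements of infinite order in a group $\Pi_0$, let $(H_j,h_j)$ be copies of $(H,h)$, and let
\[ \Pi=\langle\,\Pi_0,H_1,\dots,H_r\mid g_j=h_j\,\rangle . \]
Then $\Pi_0$ is a malnormal subgroup of $\Pi$. If the $g_j$ normally generate $\Pi_0$, then the $h_j$ normally generate $\Pi$.
\end{lem}

\begin{proof}
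The group $\Pi$ is a tree of groups, and each edge of its Bass--Serre tree joins a vertex of type $\Pi_0$ to a vertex of some type $H_j$. An element which fixes two vertices of type $\Pi_0$ therefore fixes two edges at a vertex of type $H_j$. It is trivial since $\langle h_j\rangle$ is malnormal in $H_j$. The last statement holds because $h_j$ normally generates $H_j$.
\end{proof}

\begin{lem}\label{aut}
Let $S$ and $G$ be closed orientable surface groups of genus at least two, and let $\Pi_0=S\rtimes G$ be malnormal in a group $\Pi$. Let $z,z'\in G$ be represented by homologically independent simple closed curves, and suppose that both act trivially on $S$. If $\theta\in\operatorname{Aut}\Pi$ satisfies $\theta(z')=z'$ and $\theta(z)=uzu^{-1}$, then $u\in\Pi_0$ and $\theta(S)=S$.
\end{lem}

\begin{proof}
By malnormality the centralizer $C(z)$ of $z$ in $\Pi$ lies in $\Pi_0$. The centralizer of $z$ in $G$ is $\langle z\rangle$, so $C(z)=S\x\langle z\rangle$. Likewise $C(z')=S\x\langle z'\rangle$. Thus $S=C(z)\cap C(z')$, and
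\[ \theta(S)=uC(z)u^{-1}\cap C(z'). \]
This is a nontrivial subgroup of $u\Pi_0u^{-1}\cap\Pi_0$, so $u\in\Pi_0$. The intersection is then the preimage in $\Pi_0$ of the intersection of $\langle z'\rangle$ with a conjugate of $\langle z\rangle$ in $G$. That intersection is trivial by homological independence.
\end{proof}

\section{Lagrangian tori in surface bundles}\label{bundles}

Let $\Sig=P\cup Q$ be a closed surface with area form $\sigma$, where $P$ and $Q$ meet along one circle and $Q$ has genus two. Let $q_1,q_1^*$ and $q_2,q_2^*$ be the standard curves on two disjoint handles of $Q$. Let $B$ be a closed surface with area form $\sigma_B$, written as the union of a planar surface $B_*$ and one-holed tori $B_j$. We call the $B_j$ \emph{handles}. Each contains curves $a_j,b_j$ meeting once.

Consider a flat $\Sig$--bundle $Y_0\to B$ whose holonomy consists of area-preserving diffeomorphisms supported in the interior of $P$. It has the symplectic form $\sigma+\sigma_B$, and it contains the product $Q\x B$. We take the basepoint in $\partial P\x B_*$ and join it to each handle by a path in $\{\mathrm{pt}\}\x B_*$.

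Handles will be of three kinds.
\begin{itemize}
\item An \emph{active} handle may have any holonomy.
\item A \emph{passive} handle has trivial holonomy and is labelled by a nonseparating simple closed curve $c_j$ in the interior of $P$. There will be at least one of these.
\item There is a single \emph{auxiliary} handle, also with trivial holonomy.
\end{itemize}
Over each active or passive handle we have the Lagrangian tori
\[ U_j=q_1\x a_j,\quad V_j=q_2\x b_j,\qquad\text{with duals}\quad U_j^*=q_1^*\x b_j,\quad V_j^*=q_2^*\x a_j . \]
Over the auxiliary handle we use the same formulas with $q_i$ and $q_i^*$ exchanged. Over a passive handle we also have $W_j=c_j\x a_j$, with dual $W_j^*=c_j^*\x b_j$, where $c_j^*\subset P$ meets $c_j$ once. We call the $U_j,V_j,W_j$ the \emph{standard tori}. They are disjoint, and each dual meets its own standard torus once and misses the others.

By Gompf's perturbation lemma \cite[Lemma 1.6]{G}, any chosen standard tori can be made symplectic by a small change of the form, supported near these tori and their duals. The others remain Lagrangian. We always make this change before taking symplectic sums \cite[Theorem 1.4]{G}, and we rescale the other summand so that the areas match.

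Let $Y_1$ be the sum of $Y_0$ with a copy of the elliptic surface $E(1)$ along each of the $U_j$ and $V_j$ over the passive and auxiliary handles. Let $\bar B$ be obtained from $B$ by collapsing each of these handles to a point, and put $S=\pi_1(\Sig/Q)$ and $G=\pi_1(\bar B)$.

\begin{lem}\label{Y1}
We have $\pi_1(Y_1)=S\rtimes G$. The meridian of each $W_j$ is trivial in the complement in $Y_1$ of the remaining standard tori.
\end{lem}

\begin{proof}
The complement of a smooth fiber in $E(1)$ is simply connected. So each sum kills the meridian and the fundamental group of the torus along which it is taken. In $\pi_1(Y_0)=\pi_1(\Sig)\rtimes\pi_1(B)$ this kills $q_1,q_1^*,q_2,q_2^*$, together with the $a_j,b_j$ of the passive and auxiliary handles. The first statement follows.

The meridian of $W_j$ bounds the punctured torus $W_j^*\setminus W_j$. It is therefore a commutator of two loops, one of which is $\{p\}\x b_j$ with $p\in c_j^*\setminus c_j$. Move $p$ through the connected surface $\Sig\setminus(c_j\cup q_1\cup q_2)$ to a point near $q_2$. This homotopy misses the standard tori. It ends at a pushoff of a loop on $V_j$, which is nullhomotopic in the attached copy of $E(1)$.
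\end{proof}

Our first use of these tori is a variant of Gompf's realization of finitely presented groups \cite{G}.

\begin{lem}\label{Z}
There is a closed symplectic $4$--manifold $Z$ containing a symplectic torus $F$ of self-intersection $0$ and a disjoint Lagrangian torus $R$, such that $\pi_1(Z\setminus(F\cup R))\cong H$. In this group both meridians are trivial, and each of the two tori has a basis of loops $x,y$ whose pushoffs are conjugate to $h$ and to $1$ respectively.
\end{lem}

\begin{proof}
Choose a finite presentation of $H$ with generators $e_1,\dots,e_g$, in which $e_1=h$, the word $e_g$ is a relator, and the other relators do not involve $e_g$. Replace each of the other relators $r$ by $e_gr$. Every relator now belongs to a basis of the free group $F_g$.

Let $P$ have genus $g$, and view $\Sig/Q$ as the boundary of a handlebody with fundamental group $F_g$. The kernel of $S\to F_g$ is normally generated by $g$ nonseparating meridian curves. Nielsen moves are realized by handle slides, so every element of a basis of $F_g$ is represented, up to conjugacy, by a nonseparating simple closed curve on the boundary. We may take all these curves in the interior of $P$.

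Use the trivial bundle with no active handles. Take one passive handle for each meridian curve, one for each relator, and two more labelled by a curve representing $e_1$. Call the tori $W_j$ over these last two handles $F$ and $R$. Sum $Y_1$ with $E(1)$ along all the other $W_j$, make $F$ symplectic, and leave $R$ Lagrangian. The result $Z$ has fundamental group $H$. By Lemma~\ref{Y1} and its proof, the meridians of $F$ and $R$ are trivial in the complement of $F\cup R$, so this complement has the same group. Finally, take $x=c_j$ and $y=a_j$.
\end{proof}

\section{Symplectic sums and the manifold $X$}\label{X}

Let $m_1,\dots,m_k$ generate $M$. Let $P$ have genus $2n$, with standard curves $x_i,x_i^*$ for $1\le i\le2n$. Define
\[ \rho\colon S\to H_1(P)\to\Z^{2n} \]
by sending $x_i$ to the $i$th standard column vector and $x_i^*$ to $0$.

For $N\in GL(2n,\Z)$, the matrix $N\oplus(N^T)^{-1}$ is symplectic. It is therefore induced by an area-preserving diffeomorphism $\psi$ supported in the interior of $P$, and this map satisfies $\rho\psi_*=N\rho$. Choose such maps $\psi_i$ for the matrices $m_i\oplus1$, and a map $\psi_0$ for the matrix which exchanges the two summands of $\Z^n\oplus\Z^n$. These matrices generate the group
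\[ \Lambda=(M\x M)\rtimes\Z_2\subset GL(2n,\Z). \]
The commutator $[\psi_i,\psi_0]$ induces $m_i\oplus m_i^{-1}$. This is the usual displacement trick for writing a map as a commutator.

Besides the auxiliary handle, the base $B$ has the following handles.
\begin{itemize}
\item For each $i=1,\dots,k$ there are two consecutive active handles, with holonomies $(\psi_i,\psi_0)$ and $(\psi_0,\psi_i)$. Their commutators cancel, so the flat bundle exists.
\item There are two further active handles $B_z$ and $B_{z'}$, with trivial holonomy. We denote their curves by $z,z^*$ and $z',z'^*$.
\item There are $4n$ passive handles, labelled by the curves $x_i$ and $x_i^*$.
\end{itemize}
Form $Y_1$ as in Section~\ref{bundles}, and put $\Pi_0=\pi_1(Y_1)=S\rtimes G$. Conjugation in $\Pi_0$ induces an action on $\Z^{2n}$ through $\rho$, and the image of this action is $\Lambda$.

The standard tori which remain in $Y_1$ are the $U_j,V_j$ over the active handles and all the $W_j$. Each is a product of two loops, one of which is trivial in $\Pi_0$. The other is $a_j$, $b_j$ or $c_j$ respectively. Number these other loops $g_1,\dots,g_r$. They have infinite order, they normally generate $\Pi_0$, and they include $z$ and $z'$.

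Let $Y$ be the symplectic sum of $Y_1$ with a copy of $(Z,F)$ along each of these tori. We identify $x\subset F$ with $g_j$, and $y$ with the trivial loop, suitably oriented. The manifold $Y$ contains copies $R_1,\dots,R_r$ of the Lagrangian torus $R$. By Van Kampen's theorem and Lemma~\ref{Z},
\[ \pi_1\Big(Y\setminus\bigcup R_j\Big)=\Pi=\langle\,\Pi_0,H_1,\dots,H_r\mid g_j=h_j\,\rangle . \]
Since $H$ is perfect, condition \eqref{hyp} holds with $O_j$ the complement of a neighborhood of $F$ in the $j$th copy of $Z$. Let $(X,\om')$ be the manifold obtained from $Y$ in Section~\ref{curves}, using the loops $x\subset R_j$.

\begin{prop}\label{pi}
We have $\pi_1(X\setminus L)=\Pi$, and the meridian of $L_j$ is conjugate to $g_j^{-1}$. The manifold $X$ is simply connected.
\end{prop}

\begin{proof}
The first statement follows from \eqref{mer}, since the meridian of $R_j$ is trivial. The second then follows from Lemma~\ref{mal}.
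\end{proof}

None of the perturbations, sums or transforms has changed $P\x B_z$, $P\x B_{z'}$, or the part of $Y_0$ over $B_*$. Choose closed $1$--forms $\alpha_1,\dots,\alpha_{2n}$ on $\Sig$ which represent the coordinates of $\rho$, with $\alpha_i$ supported near $x_i^*$. Choose closed $1$--forms $\beta$ and $\beta'$ on $B$, supported near $z^*$ and $z'^*$, with $\int_z\beta=\int_{z'}\beta'=1$. Then
\[ \xi_i=\alpha_i\wedge\beta,\qquad \xi_i'=\alpha_i\wedge\beta' \qquad(1\le i\le2n) \]
are closed forms on $X$ with integral periods, supported in $P\x B_z$ and $P\x B_{z'}$ respectively. Put $T_i=x_i\x z$ and $T_i^*=x_i^*\x z^*$. With suitable orientations, $\xi_i$ is dual to $T_i^*$ and $\int_{T_j}\xi_i=\delta_{ij}$.

For any closed $1$--form $\alpha$ supported in the interior of $P$, the form $\alpha\wedge\beta$ has zero product with $\sigma$, with $\sigma_B$ and with itself. The same is true of $\alpha\wedge\beta'$. Therefore
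\begin{equation}\label{sympl}
\text{adding forms of these two types to $\om'$ always gives a symplectic form.}
\end{equation}

Let $\mathcal P\subset\R$ be the finite-dimensional $\Q$--span of the periods of $\om'$. After rescaling $\om'$ we may assume that $1\notin\mathcal P$. Choose real numbers $t_i$ such that $1,t_1,\dots,t_{2n}$ are linearly independent over $\Q$ in $\R/\mathcal P$. Define
\[ \om=\om'+\sum_{i=1}^{2n}t_i\xi_i',\qquad \om_v=\om+\sum_{i=1}^nv_i\xi_i . \]
By \eqref{sympl} all these forms are symplectic and are joined to $\om'$ by linear paths of symplectic forms. The tori $T_i$ and $T_i^*$ are Lagrangian for $\om$.

\begin{lem}\label{per}
The classes of $\xi_i$ and $\xi_i'$ vanish on $\pi_2(X\setminus L)$. For $x\in S$, their fluxes in $X\setminus L$ satisfy
\[ \xi_i(x,z)=\xi_i'(x,z')=\rho(x)_i . \]
\end{lem}

\begin{proof}
Let $\bar Y$ be the bundle over $\bar B$ with fiber $\Sig/Q$, and let $p\colon Y_0\to\bar Y$ be the collapsing map. The space $\bar Y$ is aspherical, with fundamental group $\Pi_0$. The map $p$ is a homeomorphism over the interiors of $P\x B_z$ and $P\x B_{z'}$. Call the union of these two open sets $\Omega$.

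Outside $\Omega$, the map $p$ sends a tubular neighborhood of each standard torus to a point if the torus was summed with $E(1)$, and to an annulus $C_j$ with core $g_j$ if it was summed with $Z$. Attach a $K(H_j,1)$ to each $C_j$ by a cylinder joining $g_j$ to $h_j$. The resulting complex $K$ is a graph of aspherical spaces with injective edge groups, so it is aspherical.

Restrict $p$ to the complement of the tubular neighborhoods. This restriction extends to a map $X\setminus L\to K$. On the pieces coming from $E(1)$, take the extension to be constant. On a piece coming from $Z$, map into the aspherical union of $C_j$, its cylinder and $K(H_j,1)$; this is possible because the homomorphism of fundamental groups extends. The preimage of $\Omega$ is still $\Omega$, and our forms have compact support in $\Omega$. Their classes are therefore pulled back from $K$, and they vanish on spheres.

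To compute the fluxes, represent $x$ by a loop in $P$ and integrate over the tori $x\x z$ and $x\x z'$.
\end{proof}

\section{Handle slides and symplectomorphisms}\label{slides}

We first construct symplectomorphisms. The construction is the flat-bundle version of partial conjugation in Lefschetz fibrations; compare \cite{Au}.

\begin{prop}\label{exist}
For each $m\in M$ and $v'\in\R^n$ there is a diffeomorphism $f$ of $X$ with $f^*\om_{v'}=\om_{v'm}$ and $\Theta(f)=m$.
\end{prop}

\begin{proof}
Replace the handle $B_z$ by a disk $\Delta$. Since the holonomy over $B_z$ is trivial, we obtain a flat bundle over the new closed surface. The holonomies of loops in the planar surface $B_*\cup\Delta$ form the group generated by the commutators $[\psi_i,\psi_0]$. This group contains a map $\Psi$ with $\rho\Psi_*=(m\oplus m')\rho$ for some $m'\in M$.

Push $\Delta$ around the corresponding loop by an isotopy $\tau_t$ supported in the interior of $B_*\cup\Delta$, with $\tau_1$ equal to the identity near $\Delta$. By Moser's theorem we may take $\tau_1$ to be area-preserving. Lift the isotopy using the flat connection. The time-one map of the lift preserves $\sigma+\sigma_B$. It is the identity near the part of the bundle over the other handles, and it is $\Psi\x\mathrm{id}$ near $\Sig\x\Delta$.

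Now put $B_z$ back and extend this map over $\Sig\x B_z$ as $\Psi\x\mathrm{id}$. We obtain a symplectomorphism of $Y_0$ which is the identity on $Q\x B_z$ and over every other handle. These regions contain all the modifications which produced $(X,\om)$ from $Y_0$. So the map extends by the identity to a symplectomorphism $\Phi$ of $(X,\om)$. It takes $T_j$ to $\Psi(x_j)\x z$, and hence $\Theta(\Phi)=m$.

Write $\alpha_v=\sum_{i\le n}v_i\alpha_i$. The forms $\Psi^*\alpha_{v'}$ and $\alpha_{v'm}$ are cohomologous and are supported in the interior of $P$. As $Q$ is connected, their difference is $d\varphi$ for a function $\varphi$ supported in the interior of $P$. Thus
\[ \Phi^*\om_{v'}=\om_{v'm}+d\varphi\wedge\beta=\om_{v'm}+d(\varphi\beta). \]
By \eqref{sympl}, the linear path from $\om_{v'm}$ to this form consists of cohomologous symplectic forms. Composing $\Phi$ with the resulting Moser isotopy gives $f$.
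\end{proof}

We now show that no other matrices occur. For a diffeomorphism $f$ of $X$, let $\lambda(f)$ be the $2n\x2n$ matrix with entries $\int_{f(T_j)}\xi_i$. Its upper left block is $\Theta(f)$.

\begin{prop}\label{obstruct}
Let $v,v'\in\Z^n$, and suppose that $f^*\om_{v'}=\om_v$. Then $\lambda(f)\in\Lambda$ and $(v,0)=(v',0)\lambda(f)$. Moreover $\lambda$ takes compositions of such maps to products.
\end{prop}

\begin{proof}
Evaluate the equation $f^*[\om_{v'}]=[\om_v]$ on integral homology classes, and compare components in the direct sum $\mathcal P\oplus\Q t_1\oplus\dots\oplus\Q t_{2n}\oplus\Q$. This gives
\begin{equation}\label{split}
f^*[\om']=[\om'],\qquad f^*[\xi_i']=[\xi_i'],\qquad f^*\sum v_i'[\xi_i]=\sum v_i[\xi_i].
\end{equation}
Evaluating the last equation on the $T_j$ gives $(v,0)=(v',0)\lambda(f)$.

The form $f^*\om'$ is joined by a path of symplectic forms to $f^*\om_{v'}=\om_v$, and hence to $\om'$. By Theorem~\ref{link} we may isotope $f$ so that it preserves each oriented torus $L_j$. From now on we use only the isotopy class of $f$.

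Since $f$ preserves the orientation of $X$, it preserves the conjugacy class of each oriented meridian. By Proposition~\ref{pi}, the automorphism $\theta$ which it induces on $\Pi$ preserves the conjugacy classes of $z$ and $z'$. Changing the base path, we may assume that $\theta(z')=z'$ and $\theta(z)=uzu^{-1}$. Lemmas~\ref{mal} and \ref{aut} show that $u\in\Pi_0$ and $\theta(S)=S$.

For $x\in S$, Lemma~\ref{per} and the second equation of \eqref{split} give
\[ \rho(x)_i=\xi_i'(x,z')=(f^*\xi_i')(x,z')=\xi_i'(\theta x,z')=\rho(\theta x)_i . \]
So $\rho\theta=\rho$ on $S$. Let $\lambda\in\Lambda$ be the matrix by which conjugation by $u^{-1}$ acts on $\Z^{2n}$. Then
\begin{equation}\label{key}
(f^*\xi_i)(x,z)=\xi_i(\theta x,uzu^{-1})=\xi_i\big(u^{-1}\theta(x)u,\,z\big)=(\lambda\rho(x))_i .
\end{equation}
Taking $x=x_j$ shows that $\lambda(f)=\lambda\in\Lambda$.

Finally, let $f'$ be another such map, also isotoped to preserve $L$. The calculation \eqref{key} for $f'$ shows that the torus $f'(T_j)$ represents, up to conjugacy, a pair $(x,z)$ with $\rho(x)$ equal to the $j$th column of $\lambda(f')$. Applying \eqref{key} for $f$ to this pair gives $\lambda(f\circ f')=\lambda(f)\lambda(f')$.
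\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Suppose that $f^*\om_{v'}=\om_v$ with $v\ne0$. Since $(v,0)=(v',0)\lambda(f)$, the matrix $\lambda(f)$ cannot exchange the two summands. So it has the form $m\oplus m'$ with $m,m'\in M$. Thus $\Theta(f)=m$ and $v'm=v$, and $\Theta$ is multiplicative because $\lambda$ is. Proposition~\ref{exist} gives the converse.
\end{proof}

\section{Symplectic forms which are not distinguished by Seiberg--Witten invariants}\label{SWsec}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
The intersection form is unimodular on
\[ \mathcal U=H_2(P\x B_z)=H_1(P)\otimes H_1(B_z). \]
Hence $H_2(X)=\mathcal U\oplus\mathcal U^\perp$. The summand $\mathcal U$ has rank $8n$ and signature $0$, so $b^+(X)>1$. It is spanned by embedded tori of self-intersection $0$ which are Lagrangian for $\om$. Therefore $[\om]$ and $c_1$ vanish on $\mathcal U$. By the adjunction inequality \cite{KM}, so does every Seiberg--Witten basic class.

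Given $g\in GL(n,\Z)$, put $N=g\oplus1$. Let $I_g$ be the isometry which is $(N\oplus(N^T)^{-1})\otimes1$ on $\mathcal U$ and the identity on $\mathcal U^\perp$. It fixes $[\om]$, $c_1$ and all basic classes. It preserves the homology orientation because $Sp(4n,\R)$ is connected, and so it preserves the Seiberg--Witten invariant. The classes $[\xi_i]$ vanish on $\mathcal U^\perp$, and evaluating on $\mathcal U$ gives $I_g^*[\om_v]=[\om_{vg}]$. By Freedman's theorem \cite{Fr}, $I_g$ is induced by a homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (a), take $n=2$ and $M$ trivial, and let $v$ range over the primitive vectors. These form one orbit of $GL(2,\Z)$.

For (b), let $A,A'$ freely generate a subgroup of $SL(2,\Z)$, and let $J_0=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $M\subset GL(4,\Z)$ be the free group generated by $A\oplus J_0$ and $A'\oplus1$. The stabilizer of $v=(0,0,1,0)$ is the kernel of a surjection $M\to\Z$, so it is not finitely generated. The matrix $\Theta(f)$ depends only on the action of $f$ on homology. By Theorem~\ref{main}(a), $\Theta$ maps the image of $\operatorname{Symp}(X,\om_v)$ in $\operatorname{Aut}H_2(X;\Z)$ onto this stabilizer. So that image is not finitely generated, whereas arithmetic groups are.

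For (c), Mihailova \cite{Mi} found a finitely generated subgroup $M$ of $F_2\x F_2\subset SL(4,\Z)$ with unsolvable membership problem. Let $M$ act by right multiplication on the lattice $\Z^{16}$ of $4\x4$ integer matrices. The orbit of the identity matrix is $M$ itself. So for $v\in SL(4,\Z)$, the form $\om_v$ is symplectomorphic to $\om_{\mathrm{id}}$ if and only if $v\in M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dich}]
Take $n=2$ and $M$ trivial, and suppose that (ii) fails. The map $g\mapsto I_g$ is a homomorphism. So for all $g$ in a subgroup of finite index in $GL(2,\Z)$, the isometry $I_g$ is induced by a diffeomorphism $f_g$. Fix a nonzero $v\in\Z^2$. The forms $f_g^*\om_{vg^{-1}}$ all have the cohomology class and the Chern class of $\om_v$. The vectors $vg^{-1}$ take infinitely many values, and by Theorem~\ref{main}(a) different values give nonsymplectomorphic forms.
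\end{proof}

\section{Discussion}

Our forms have irrational periods. We used this in \eqref{split} to separate the flux from the areas of spheres in $X\setminus L$. The argument as it stands says nothing about integral forms.

The link $L$ is canonical only for the symplectic structure, and we have no reason to think that every diffeomorphism of $X$ preserves it. When $M$ is trivial, a single diffeomorphism inducing some $I_g$ with $g\ne1$ would give two cohomologous forms on $X$ which are not symplectomorphic. On the other hand, a proof that no such diffeomorphism exists would require a smooth invariant of a closed simply connected $4$--manifold which distinguishes the classes $[T_i^*]$ from one another. All of these classes are represented by Lagrangian tori, and all are orthogonal to every basic class. We do not know which of the two possibilities occurs.

\end{document}
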